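\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\dbar}{\bar\partial}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{RHproblem}[theorem]{RH problem}
\numberwithin{equation}{section}

\begin{document}

\title[Focusing NLS equation with spectral singularities]
{Long-time asymptotics of the focusing nonlinear Schr\"odinger equation: arbitrary spectral singularities and the sharp decay rate}
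\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every initial datum in $H^{1,1}(\R)$ that generates no solitons, we prove a long-time asymptotic formula for the focusing cubic nonlinear Schr\"odinger equation, uniformly on the whole line. Nothing is assumed about the spectral singularities, which may be infinite in number and of infinite order. The leading term is a plane wave whose amplitude and wave number solve two explicit equations. It follows that every such solution decays at least like $t^{-1/3}$, and that the linear rate $t^{-1/2}$ holds exactly when there is no spectral singularity. The exponent $1/3$ is sharp: each exponent in $[1/3,1/2)$ is attained by a solitonless Schwartz solution. The proof uses the $\dbar$-steepest descent method, with an extension built from half-line Jost solutions and with a three-circles argument in place of small-norm theory.
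\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1972, Zakharov and Shabat \cite{ZS} integrated the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
iq_t+q_{xx}+2|q|^2q=0,\qquad q(x,0)=q_0(x),
\end{equation}
by inverse scattering. The fate of a solution depends on the zeros of a conserved function $a(k)$, the reciprocal of the transmission coefficient. Zeros in the upper half-plane are eigenvalues and produce solitons. Zeros on the real line are called \emph{spectral singularities}.

When there are no zeros of either kind, the solution decays like $t^{-1/2}$ and has the form found by Zakharov and Manakov \cite{ZM}. Formulas of this type became theorems through the steepest descent method for Riemann--Hilbert (RH) problems of Deift and Zhou \cite{DZ93,DZ03} and its $\dbar$ version \cite{MM,DM}. Borghese, Jenkins and McLaughlin \cite{BJM} obtained the asymptotics of \eqref{NLS} for data in $H^{1,1}(\R)$ with simple eigenvalues, and Wang, Chen and Fan \cite{WCF} allowed multiple eigenvalues. Both works exclude spectral singularities, near which the jump matrix is unbounded.

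Spectral singularities are not generic, but a continuous family of data can acquire a soliton only by passing through one. The datum $\frac12\sech x$ is an example \cite{SY}. Zhou \cite{Zhou89} extended the inverse scattering transform to arbitrary spectral singularities and showed that a Schwartz potential may have infinitely many. Kamvissis \cite{Kam} studied the effect of a single singularity on the long-time behavior. Near the corresponding ray he found a genus-zero wave of size $(\ln t/t)^{1/2}$. Jenkins, Liu, Perry and Sulem \cite{JLPS} review these results and raise the same question for the derivative NLS equation. To our knowledge, neither the leading term nor the rate of decay has been determined for general spectral singularities, even for solitonless Schwartz data. A slower rate is known for the rogue wave of infinite order of Bilman, Ling and Miller \cite{BLM}, which decays like $t^{-1/3}$. That solution, however, has nonintegrable tails of size $|x|^{-3/4}$.

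We settle this problem for all solitonless data in $H^{1,1}(\R)$. For such data $\log a$ is a multiple of the Cauchy transform of a positive measure $\mu$ on $\R$. Put
\begin{equation}\label{Theta}
\Theta=-2x\xi-4t\xi^2+2tA^2+\frac12\int_\R\frac{\dd\mu(s)}{|s-\xi-iA|},\qquad \xi\in\R,\quad A\ge0 .
\end{equation}
We show that
\[
q(x,t)=iA\,e^{i\Theta-i\arg b(\xi)}+\OO(t^{-5/12})
\]
uniformly in $x$. Here $b$ is the second scattering coefficient, and $(\xi,A)$ is the stationary point of $\Theta$ in the sense of Proposition~\ref{prop:alpha}. A finer form of the error term gives the exact asymptotics of $\|q(\cdot,t)\|_{L^\infty}$ whenever a spectral singularity is present. The optimal decay rate of solitonless solutions turns out to be $t^{-1/3}$, also within the Schwartz class.

Degenerate scattering data also arise in the work of Wang and Zhu \cite{WZ}. The reflection coefficients of the good Boussinesq equation degenerate at $k=0$. Those authors pass, by a Miura transformation, to a related spectral problem with regular $H^1$ data, and they carry out a $\dbar$-analysis that remains uniform as the stationary points approach the degenerate point. We follow them in using a $\dbar$-analysis with $H^1$ data. The role of the regular problem is played here by the two half-line problems, whose Jost vectors are of class $H^1$ and never degenerate.

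Several other ingredients are also borrowed. Half-line data were used to avoid spectral singularities in \cite{Zhou89}, and the entire solution of the Lax pair is the basis of \cite{BM}. Our nonanalytic extension is the smooth solution of the B\'ezout equation familiar from the corona theorem \cite{Gar}. The $g$-function method goes back to \cite{DVZ}, its genus-zero form for this problem to \cite{Kam}, and the Airy parametrix to \cite{DKMVZ}. Our parametrization of the stationary point resembles Biane's description of free convolution with a semicircle law \cite{Biane}.

Two further steps allow $\mu$ to be arbitrary. First, the phase factors as $2t\lambda^3G$, where $\lambda$ is a square root and $G$ is the Cauchy transform of a probability measure. As a result, one family of contours serves for every $\mu$. Second, the deformed problem is bounded by a three-circles argument, which does not require the jumps to be small.

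Section~\ref{sec:main} states the results. Section~\ref{sec:direct} collects what is needed from direct scattering, and Section~\ref{sec:phase} constructs the stationary point and the phase functions. The steepest descent analysis occupies Section~\ref{sec:dbar}. Section~\ref{sec:rates} derives the decay rates and builds the examples. Appendix~\ref{app} contains the Airy model.

\subsection{Notations}
\begin{itemize}
\item $C$ and $c$ are positive constants that depend only on $q_0$, as do the constants implied by $\OO$. We write $f\asymp g$ for $cg\le f\le Cg$.
\item $\CC^+$ is the open upper half-plane, $y=\im k$, and $\mathrm d^2k$ is area measure.
\item $|\cdot|$ is the Euclidean norm of a vector or the operator norm of a matrix. The matrix with columns $v,w$ is $(v,w)$, and $e_1,e_2$ is the standard basis of $\CC^2$.
\item $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices, and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
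\item $H^{1,1}(\R)=\{f\in H^1(\R):xf\in L^2(\R)\}$, and $\mathcal S(\R)$ is the Schwartz space.
\end{itemize}

\section{Main Results}\label{sec:main}

Equation \eqref{NLS} is globally well posed in $H^{1,1}(\R)$ \cite{Caz}. Its Lax pair is
\begin{equation}\label{Lax}
\Psi_x=(-ik\sigma_3+Q)\Psi,\qquad
\Psi_t=\bigl(-2ik^2\sigma_3+2kQ+i\sigma_3(Q_x-Q^2)\bigr)\Psi,\qquad
Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}.
\end{equation}
Let $\theta=kx+2k^2t$. For $\im k\ge0$, the Jost solutions $\phi$ and $\psi$ are the vector solutions of the first equation with
\[
\phi e^{i\theta}\to e_1\quad(x\to-\infty),\qquad \psi e^{-i\theta}\to e_2\quad(x\to+\infty).
\]
Write $\phi_0(k)$ and $\psi_0(k)$ for their values at $x=t=0$. The scattering coefficients are
\[
a(k)=\det(\phi_0,\psi_0)\quad(\im k\ge0),\qquad b(k)=\overline{\psi_0}^{\,T}\phi_0\quad(k\in\R).
\]
They satisfy $|a|^2+|b|^2=1$ on $\R$. If $a$ has no zeros in $\overline{\CC^+}$, one sets $r=b/a$ and recovers $q=2i\lim_{k\to i\infty}k\,m_{12}$ from the following uniquely solvable problem.

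\begin{RHproblem}\label{rhp}
Find a $2\times2$ matrix $m(x,t,k)$, analytic in $\CC\setminus\R$ and continuous up to $\R$ from each side, such that $m\to I$ as $k\to\infty$ and
\[
m_+=m_-\begin{pmatrix}1&\bar re^{-2i\theta}\\0&1\end{pmatrix}\begin{pmatrix}1&0\\re^{2i\theta}&1\end{pmatrix},\qquad k\in\R .
\]
\end{RHproblem}

This formulation fails at a spectral singularity, and we use it only to construct examples. Our sole hypothesis is the following.

\begin{assumption}\label{ass}
The datum $q_0\in H^{1,1}(\R)$ is nonzero, and $a(k)\ne0$ for $\im k>0$.
\end{assumption}

\begin{proposition}\label{prop:mu}
Under Assumption~\ref{ass} there is a positive measure $\mu$ of total mass $M=\|q_0\|_{L^2}^2$ such that
\begin{equation}\label{loga}
\log a(k)=\frac i2\int_\R\frac{\dd\mu(s)}{s-k},\qquad k\in\CC^+ .
\end{equation}
Its absolutely continuous part has density $\frac2\pi\ln\frac1{|a(s)|}$. Its singular part is carried by the real zeros of $a$.
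\end{proposition}

\begin{proposition}\label{prop:alpha}
For each $x\in\R$ and $t>0$ there is exactly one point $\alpha=\xi+iA$, with $\xi\in\R$ and $A\ge0$, such that
\begin{gather}
\int_\R\frac{\dd\mu(s)}{|s-\alpha|^3}\le8t,\quad\text{with equality if }A>0,\label{end1}\\
x+4t\xi=\frac14\int_\R\frac{(s-\xi)\dd\mu(s)}{|s-\alpha|^3}.\label{end2}
\end{gather}
For fixed $t$, the map $x\mapsto\xi$ is a decreasing homeomorphism of $\R$.
\end{proposition}

These propositions are proved in Sections~\ref{sec:direct} and \ref{sec:phase}. For $A>0$, conditions \eqref{end1} and \eqref{end2} say that $\partial_A\Theta=\partial_\xi\Theta=0$.

\subsection{Statement of the main theorems}

\begin{theorem}\label{thm:main}
Let $q$ solve \eqref{NLS} under Assumption~\ref{ass}. Let $\alpha=\xi+iA$ be as in Proposition~\ref{prop:alpha}, let $\Theta$ be given by \eqref{Theta}, and set
\[
R=\frac1{8t}\int_\R\frac{\dd\mu(s)}{|s-\alpha|^2}.
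\]
Then, as $t\to+\infty$, uniformly in $x\in\R$,
\begin{equation}\label{main}
q(x,t)=iA\,e^{i\Theta-i\arg b(\xi)}+\OO\bigl(R^{1/2}t^{-1/4}+t^{-1/2}\bigr),
\end{equation}
where $\arg b(\xi)$ is arbitrary if $b(\xi)=0$. Moreover $A\le R\le\frac12M^{1/3}t^{-1/3}$, so the error is always $\OO(t^{-5/12})$.
\end{theorem}

\begin{theorem}\label{thm:rates}
Under Assumption~\ref{ass}, put $A_*(t)=\max_xA(x,t)$. As $t\to+\infty$:
\begin{enumerate}[(i)]
\item $\|q(\cdot,t)\|_{L^\infty}=A_*+\OO(A_*^{1/2}t^{-1/4})$, and
\[
t^{1/3}\|q(\cdot,t)\|_{L^\infty}\to\frac12\max_{s\in\R}\mu(\{s\})^{1/3}\le\frac12\|q_0\|_{L^2}^{2/3}.
\]
\item If $a$ has no real zero, then $t^{1/2}\|q(\cdot,t)\|_{L^\infty}$ is bounded. Otherwise it tends to infinity, and $\|q(\cdot,t)\|_{L^\infty}/A_*\to1$.
\item Suppose that the real zeros $s_j$ of $a$ form a nonempty finite set, and that $|a(k)|\asymp|k-s_j|^{n_j}$ near $s_j$ in $\overline{\CC^+}$. Then, with $n=\max_jn_j$,
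\[
\|q(\cdot,t)\|_{L^\infty}\sim\Bigl(\frac{n\ln t}{4\pi t}\Bigr)^{1/2}.
\]
\item If $\mu(\{s_0\})=M_0>0$, then, locally uniformly in $X\in\R$,
\[
t^{2/3}\bigl|q(-4s_0t+t^{2/3}X,\,t)\bigr|^2\to\max\Bigl\{\frac{M_0^{2/3}}4-\frac{X^2}{36},\,0\Bigr\}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:ex}
For every $\gamma\in[\frac13,\frac12)$ there is $q_0\in\mathcal S(\R)$, with no eigenvalues and exactly one spectral singularity, such that $t^\gamma\|q(\cdot,t)\|_{L^\infty}$ has a finite positive limit as $t\to+\infty$.
\end{theorem}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:dbar}, and Theorems~\ref{thm:rates} and \ref{thm:ex} in Section~\ref{sec:rates}.

\begin{remark}
When a spectral singularity is present, the error in \eqref{main} is $o(\|q(\cdot,t)\|_{L^\infty})$. When none is present, both terms are $\OO(t^{-1/2})$, and \cite{BJM} gives the finer description. We do not treat eigenvalues, and we do not claim that the exponent $5/12$ is optimal.
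\end{remark}

\subsection{Comparison with known formulas}
These comparisons are not used in the proofs. Where $\mu$ has a continuous positive density, \eqref{end1} and \eqref{end2} give $\xi\approx-x/4t$ and $A^2\approx\frac1{2\pi t}\ln\frac1{|a(\xi)|}$. This is the amplitude of \cite{ZM}. Theorem~\ref{thm:rates}(iii) gives the rate of \cite{Kam}. It covers all exponentially decaying solitonless data with a spectral singularity, since $a$ is then analytic across $\R$. The parabola in (iv) has integral $M_0$, so it carries all the mass of the atom. For $M_0=8$ it agrees, after rescaling time, with the large-time profile in \cite{BLM}.

\section{The Direct Scattering}\label{sec:direct}

The first lemma is standard; compare \cite{Zhou98,DZ03}.

\begin{lemma}\label{lem:Jost}
The vectors $\phi e^{i\theta}$ and $\psi e^{-i\theta}$ are analytic in $\CC^+$, continuous in $\overline{\CC^+}$, and of norm at most $1$. They tend to $e_1$ and $e_2$ as $k\to\infty$. Along every vertical line,
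\begin{equation}\label{recover}
2ik\,e_1^T\psi(x,t,k)e^{-i\theta}\to q(x,t)\qquad(y\to+\infty).
\end{equation}
The vectors $\phi_0$ and $\psi_0$ are uniformly H\"older continuous of order $\frac12$ in $\overline{\CC^+}$, their norms are bounded below, and their derivatives are bounded in $L^2(\R+iy)$ uniformly in $y>0$.
\end{lemma}

\begin{proof}
We treat $f=\psi e^{-i\theta}$; the other vector is symmetric. It solves the Volterra system
\[
f_1(x)=-\int_x^\infty e^{2ik(x'-x)}q(x')f_2(x')\dd x',\qquad f_2(x)=1+\int_x^\infty\bar q(x')f_1(x')\dd x'.
\]
Since $q\in L^1$, iteration and the Riemann--Lebesgue lemma give analyticity, continuity and the limit at infinity. We have $\partial_x|f|^2=4y|f_1|^2\ge0$, so $|f|\le1$. The first equation gives \eqref{recover}, because $q$ is bounded and continuous.

At $x=t=0$, the $n$-th iterate is an integral over $0<x_1<\dots<x_n$. Its integrand consists of $n$ factors $q_0$ or $\bar q_0$ and the exponential $e^{2ikv}$, where $v=x_n-x_{n-1}+x_{n-2}-\cdots\in[0,x_n]$. Take $v$ as a variable in place of $x_n$. Minkowski's inequality then gives
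\[
\psi_0(k)=e_2+\int_0^\infty K(v)e^{2ikv}\dd v,\qquad \|(1+v)K\|_{L^2}\le e^{\|q_0\|_{L^1}}\|(1+|x|)q_0\|_{L^2}.
\]
The H\"older bound follows from the Cauchy--Schwarz inequality, and the $L^2$ bound from Plancherel's theorem. Finally, $\psi_0$ never vanishes and tends to $e_2$, so its norm is bounded below.
\end{proof}

\begin{lemma}\label{lem:Phi}
For each $(x,t)$ there is an entire matrix $\Phi(k)$ of determinant $1$, unitary for real $k$, such that $\phi=\Phi\phi_0$ and $\psi=\Phi\psi_0$ in $\overline{\CC^+}$.
\end{lemma}

\begin{proof}
For Schwartz data, $\phi$ and $\psi$ solve both equations in \eqref{Lax}. We then take for $\Phi$ the matrix solution that equals $I$ at $x=t=0$. The matrix $i\sigma_3(Q_x-Q^2)$ is anti-Hermitian. Hence Gronwall's inequality bounds $\Phi$, locally uniformly in $k$, in terms of $x$, $t$ and $\sup|q|$ alone.

For general data, approximate $q_0$ in $H^{1,1}$ by Schwartz functions. The solutions converge in $C([0,t];H^{1,1})$, so the Jost solutions converge. By Montel's theorem the matrices $\Phi$ converge along a subsequence, and the limit has the stated properties.
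\end{proof}

\subsection*{The Proof of Proposition~\ref{prop:mu}}
By Lemma~\ref{lem:Jost}, $|a|\le1$ and $a\to1$ at infinity. Choose the branch of $\log a$ that vanishes at infinity. Then $-2i\log a$ is a Herglotz function. Evaluating the determinant at $x=-\infty$ gives $a=1+\int_\R\bar q_0f_1\dd x$. By \eqref{recover} and dominated convergence, $2ik\log a\to M$ as $k\to i\infty$. The Herglotz representation now yields \eqref{loga} with $\mu(\R)=M$. Its real part reads
\begin{equation}\label{Poisson}
\ln\frac1{|a(k)|}=\frac12\int_\R\frac{y\dd\mu(s)}{|s-k|^2}.
\end{equation}
The remaining statements follow from Stieltjes inversion and the continuity of $a$ up to $\R$. \qed

\section{The Stationary Point and the Phase Functions}\label{sec:phase}

Throughout the rest of the paper we write
\[
z=k-\xi,\qquad \sigma=s-\xi,\qquad \ell=|s-\alpha|,\qquad \mathcal I(\xi,A)=\int_\R\ell^{-3}\dd\mu .
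\]
The function $\mathcal I(\xi,\cdot)$ decreases strictly from $\mathcal I(\xi,0)\in(0,\infty]$ to $0$. Thus, for given $\xi$ and $t$, condition \eqref{end1} determines a unique $A=A_t(\xi)$. With this value of $A$, define the probability measure
\[
\mathrm dP=\frac{\mathrm d\mu}{8t\ell^3}+\Bigl(1-\frac{\mathcal I(\xi,A)}{8t}\Bigr)\delta_\xi .
\]
The second term is present only if $A=0$, and then $\ell=0$ at its support. Hence $\ell^3\dd P=\mathrm d\mu/8t$ in all cases. H\"older's inequality gives
\begin{equation}\label{AR}
A\le R=\int\ell\dd P\le\Bigl(\frac M{8t}\Bigr)^{1/3}.
\end{equation}
Condition \eqref{end2} becomes
\begin{equation}\label{xt}
x=\mathcal X_t(\xi):=-4t\xi+2t\int\sigma\dd P .
\end{equation}

\subsection*{The Proof of Proposition~\ref{prop:alpha}}
For $A_1>0$, the inequalities $A_t(\xi)\lessgtr A_1$ are equivalent to $\mathcal I(\xi,A_1)\lessgtr8t$. So $A_t$ is continuous. If $|\xi-\xi_0|<\delta/2$, the set $|s-\xi_0|<\delta$ contributes at most $2\delta$ to $\int\sigma\dd P$, and the rest of the integral is continuous in $\xi$. Hence $\mathcal X_t$ is continuous. It is onto by \eqref{AR}. It remains to show that it decreases strictly.

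On the open set $\{A_t>0\}$, differentiating $\mathcal I=8t$ gives $\int(\sigma-AA')\ell^{-5}\dd\mu=0$. Therefore
\[
\mathcal X_t'=-4t+\frac14\int\Bigl(\frac{3\sigma^2-3\sigma AA'}{\ell^5}-\frac1{\ell^3}\Bigr)\dd\mu
=-\frac34A^2(1+A'^2)\int\frac{\mathrm d\mu}{\ell^5}<0 .
\]
Next let $\xi_1>\xi_2$ be two zeros of $A_t$. By \eqref{end1} they are not atoms of $\mu$. For $s\ne\xi_1,\xi_2$,
\[
\frac{s-\xi_1}{|s-\xi_1|^3}-\frac{s-\xi_2}{|s-\xi_2|^3}<(\xi_1-\xi_2)\Bigl(\frac1{|s-\xi_1|^3}+\frac1{|s-\xi_2|^3}\Bigr).
\]
Indeed, the left side is negative if $\xi_2<s<\xi_1$. Otherwise it equals $\int_{\xi_2}^{\xi_1}2|s-\xi|^{-3}\dd\xi$, and the integrand is strictly convex. Integrating against $\mu$ and using \eqref{end1} gives $\mathcal X_t(\xi_1)<\mathcal X_t(\xi_2)$. So $\mathcal X_t$ decreases strictly on the closed set $\{A_t=0\}$ and on the closure of each complementary interval, hence on $\R$. \qed

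\subsection*{The phase functions}
Fix $(x,t)$ and the corresponding $\alpha$. Let
\[
G(k)=\int\frac{\mathrm dP(s)}{k-s},\qquad k\in\CC^+ .
\]
Then $-\pi<\arg G<0$, and
\begin{equation}\label{G}
\Bigl|\frac{G'}G\Bigr|\le\frac1y,\qquad |\im G|\ge\frac y{(|z|+R)^2},\qquad |zG-1|\le\frac Ry .
\end{equation}
The first bound is the Schwarz--Pick lemma. The second is Jensen's inequality applied to $|\im G|=y\int|k-s|^{-2}\dd P$. The third follows from $zG-1=\int\sigma(k-s)^{-1}\dd P$.

Let $\Sigma_0$ be the vertical segment from $\xi$ to $\alpha$. The function
\[
\lambda(k)=\sqrt{z^2+A^2},\qquad\lambda\sim z\quad(k\to\infty),
\]
maps $\CC^+\setminus\Sigma_0$ conformally onto $\CC^+$. It is positive on the right side of $\Sigma_0$ and changes sign across $\Sigma_0$. Define two more arcs and three regions by
\[
\Sigma_j=\Bigl\{\arg\lambda=\frac{j\pi}3\Bigr\}\quad(j=1,2),\qquad
\Omega_j=\Bigl\{\frac{(j-1)\pi}3<\arg\lambda<\frac{j\pi}3\Bigr\}\quad(j=1,2,3).
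\]
The three arcs meet at $\alpha$. The region $\Omega_1$ borders $(\xi,\infty)$, the region $\Omega_3$ is its mirror image, and $\Omega_2$ contains the vertical ray above $\alpha$. For $\re z>0$ we have $\arg(k-\alpha)\le\arg\lambda\le\arg z$. Hence
\begin{equation}\label{geom}
\{0<\arg z<\pi/3\}\subset\Omega_1\subset\{\re z>0,\ y<A+\sqrt3\re z\}.
\end{equation}
On $\CC^+\setminus\Sigma_0$ we set
\begin{equation}\label{uh}
u=2t\lambda^3G,\qquad h_\pm=\pm u-\frac i2\log a=2t\int\frac{\pm\lambda^3-\ell^3}{k-s}\dd P(s).
\end{equation}
The last equality follows from \eqref{loga}. Note that $e^{2ih_\pm}=ae^{\pm2iu}$, and that $h_+$ continues through $\Sigma_0$ to $h_-$. Since $\lambda^3$ is real on the arcs,
\begin{equation}\label{arcs}
|e^{2iu}|\ \text{ on }\Sigma_1\quad\text{and}\quad|e^{-2iu}|\ \text{ on }\Sigma_0\cup\Sigma_2\quad\text{are equal to}\quad e^{-4t|\lambda|^3|\im G|}.
\end{equation}
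Here and below, $u$ on $\Sigma_0$ is taken from the right.

\begin{lemma}\label{lem:h}
\begin{enumerate}[(i)]
\item The function $h_+-\theta$ is bounded and continuous on $\overline\Omega_1\cup\overline\Omega_2$ and tends to $\Theta/2$ at infinity. The function $h_-+\theta$ is bounded and continuous on $\overline\Omega_2\cup\overline\Omega_3$ and tends to $-\Theta/2$. These bounds may depend on $(x,t)$. Moreover, $h_+$ is real on $(\xi,\infty)$ and $h_-$ is real on $(-\infty,\xi)$.
\item We have $|e^{2ih_+}|\le e^{-ty|\re z|}$ in $\overline\Omega_1$ and $|e^{2ih_-}|\le e^{-ty|\re z|}$ in $\overline\Omega_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $h_+$. The proof for $h_-$ is the same with $\lambda$ replaced by $-\lambda$. Since $\lambda^2-\ell^2=z^2-\sigma^2$, the integrand in \eqref{uh} is
\[
F_s(k)=\frac{\lambda^3-\ell^3}{z-\sigma}=\lambda(z+\sigma)+\ell^2\,\frac{z+\sigma}{\lambda+\ell}.
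\]
For $0\le\arg\lambda\le2\pi/3$ we have $|\lambda+\ell|\ge\frac12(|\lambda|+\ell)$ and $|z+\sigma|\le2(|\lambda|+\ell)$. So the last fraction is bounded by $4$, and it tends to $1$ at infinity. By \eqref{xt}, $\theta(k)=\theta(\xi)+2tz\int(z+\sigma)\dd P$. Therefore
\[
h_+-\theta=-\theta(\xi)+2t(\lambda-z)\int(z+\sigma)\dd P+2t\int\ell^2\,\frac{z+\sigma}{\lambda+\ell}\dd P .
\]
This is bounded, continuous, and real on $(\xi,\infty)$. It tends to $-\theta(\xi)+tA^2+\frac14\int\ell^{-1}\dd\mu=\Theta/2$. This proves (i).

For (ii) it suffices to show that $\im F_s\ge\frac14y\re z$ in $\Omega_1$. On $(\xi,\infty)$ both sides vanish. On $\Sigma_0$ we have $0\le\lambda\le A\le\ell$, so $\im F_s=y(\ell^3-\lambda^3)/|z-\sigma|^2\ge0$. On $\Sigma_1$ put $\rho^2=|\lambda|^2+\ell^2$, so that $\rho^2\ge|z|^2+\sigma^2$. Then
\[
\im F_s=y\,\frac{|\lambda|^3+\ell^3}{|z-\sigma|^2}\ge y\,\frac{\rho^3/\sqrt2}{2\rho^2}\ge\frac{y|z|}4 .
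\]
The function $\im F_s-\frac14y\re z$ is harmonic and grows at most like $|\lambda|^2$. In the variable $\lambda$, the region $\Omega_1$ is a sector of opening $\pi/3$. The Phragm\'en--Lindel\"of principle completes the proof.
\end{proof}

\section{The $\dbar$-Steepest Descent Analysis}\label{sec:dbar}

In this section $t$ exceeds a constant that depends only on $q_0$. Multiplying $q$ by $e^{i\omega}$, with $\omega$ real, multiplies $b$ by $e^{-i\omega}$ and changes neither $a$ nor any constant. We may therefore assume that $b(\xi)\ge0$.

\subsection{The first deformation}

For a nonzero vector $v$ put $v^\sharp=(\bar v_2,-\bar v_1)^T/|v|^2$. Then $\det(v^\sharp,v)=1$, and $(v^\sharp,v)\in SU(2)$ if $|v|=1$. We apply this to $\phi_0$ and $\psi_0$, and define $b_\pm$ and $a_*$ on $\overline{\CC^+}$ by
\begin{equation}\label{T}
T=(\psi_0^\sharp,\psi_0)^{-1}(\phi_0^\sharp,\phi_0)=\begin{pmatrix}b_-&a\\a_*&b_+\end{pmatrix}.
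\end{equation}
By Lemma~\ref{lem:Jost}, $T$ is bounded and H\"older continuous of order $\frac12$, and $\det T=1$. On $\R$ we have $b_+=b$, $b_-=\bar b$ and $a_*=-\bar a$. Equation \eqref{T} gives
\begin{equation}\label{rel}
\phi_0-b_+\psi_0=a\psi_0^\sharp,\qquad\psi_0-b_-\phi_0=-a\phi_0^\sharp .
\end{equation}
Apply $\dbar$ to the identities $\det(\psi_0^\sharp,\psi_0)=\det(\phi_0^\sharp,\phi_0)=1$ and to \eqref{rel}. This yields scalar functions $\beta_\pm$ with
\begin{equation}\label{beta}
\dbar\psi_0^\sharp=\beta_+\psi_0,\qquad\dbar\phi_0^\sharp=\beta_-\phi_0,\qquad\dbar b_+=-a\beta_+ .
\end{equation}
The function $\beta=|\beta_+|+|\beta_-|$ is at most $C(|\phi_0'|+|\psi_0'|)$. So it is bounded in $L^2(\R+iy)$ uniformly in $y$. Thus $b_+/a$ is an extension of $r$ whose $\dbar$-derivative is unaffected by the spectral singularities.

On $\CC^+\setminus\Sigma_0$ define three matrices of determinant $1$:
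\begin{equation}\label{mj}
\begin{aligned}
m_1&=a^{-1/2}(\phi-b_+\psi,\ \psi)\,e^{iu\sigma_3}=\Phi\,(\psi_0^\sharp,\psi_0)\,e^{ih_+\sigma_3},\\
m_2&=a^{-1/2}(\phi,\ \psi)\,e^{iu\sigma_3}=(\phi e^{-ih_-},\ \psi e^{-ih_+}),\\
m_3&=a^{-1/2}(\phi,\ \psi-b_-\phi)\,e^{iu\sigma_3}=\Phi\,(\phi_0,-\phi_0^\sharp)\,e^{-ih_-\sigma_3}.
\end{aligned}
\end{equation}
The matrix $m_j$ will be used in $\Omega_j$. The next lemma lists the conditions of the resulting RH $\dbar$-problem.

\begin{lemma}\label{lem:m}
\begin{enumerate}[(i)]
\item For fixed $(x,t)$, each $m_j$ is bounded in $\Omega_j$. The boundary values of $m_1$ on $(\xi,\infty)$ and of $m_3$ on $(-\infty,\xi)$ are taken continuously and lie in $SU(2)$.
\item In $\CC^+\setminus\Sigma_0$,
\begin{equation}\label{jump12}
m_2=m_1\begin{pmatrix}1&0\\b_+e^{2iu}&1\end{pmatrix}=m_3\begin{pmatrix}1&b_-e^{-2iu}\\0&1\end{pmatrix}.
\end{equation}
Near an interior point of $\Sigma_0$, continue $u$, $h_+$ and $m_1$ from the right, and $h_-$ and $m_3$ from the left. Then
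\begin{equation}\label{jump0}
m_3J=m_1\begin{pmatrix}b_-&e^{-2iu}\\a_*e^{2ih_+}&b_+\end{pmatrix}.
\end{equation}
\item The matrix $m_2$ is analytic, and
\begin{equation}\label{dbarm}
\dbar m_1=m_1\begin{pmatrix}0&0\\\beta_+e^{2ih_+}&0\end{pmatrix},\qquad
\dbar m_3=m_3\begin{pmatrix}0&-\beta_-e^{2ih_-}\\0&0\end{pmatrix}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (ii) and (iii) follow directly from \eqref{T}, \eqref{beta} and \eqref{mj}. The right-hand expressions in \eqref{mj}, with Lemmas~\ref{lem:Phi} and \ref{lem:h}(i), give local boundedness and the boundary values. By Lemmas~\ref{lem:Jost} and \ref{lem:h}(i), $\psi e^{-ih_+}$ is bounded in $\Omega_1\cup\Omega_2$ and $\phi e^{-ih_-}$ is bounded in $\Omega_2\cup\Omega_3$. The first column of $m_1$ is
\[
a^{-1}\bigl(\phi e^{i\theta}-b_+e^{2i\theta}\,\psi e^{-i\theta}\bigr)e^{i(h_+-\theta)}.
\]
For large $k\in\Omega_1$ we have $|a|\ge\frac12$ and $|e^{2i\theta}|\le1$, so this column is bounded. The second column of $m_3$ is symmetric.
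\end{proof}

The following estimates are of the usual $\dbar$ type \cite{DM,WZ}.

\begin{lemma}\label{lem:int}
Let $\mathcal W=\beta e^{-ty|\re z|}$ in $\Omega_1\cup\Omega_3$ and $\mathcal W=0$ elsewhere. Let $B\subset\CC^+$ be a disc of radius $\rho$. For every $k_1\in\CC$,
\[
\iint\frac{\mathcal W\dd^2k}{|k-k_1|}\le Ct^{-1/6},\quad
\iint\mathcal W\dd^2k\le Ct^{-2/3},\quad
\iint_B\frac{\beta\dd^2k}{|k-k_1|}\le C\rho^{1/2},\quad
\iint_B\beta\dd^2k\le C\rho^{3/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{geom}, $\mathcal W\le\beta\,e^{-ty|\re z|/2}e^{-t(y-A)_+^2/4}$. Apply the Cauchy--Schwarz inequality on horizontal lines. The $L^2$ norm of $|k-k_1|^{-1}$ on such a line is $\sqrt\pi\,|y-\im k_1|^{-1/2}$, and that of $e^{-ty|\re z|/2}$ is $\sqrt2\,(ty)^{-1/2}$. For every real $y_1$, \eqref{AR} gives
\[
\int_0^\infty e^{-t(y-A)_+^2/4}|y-y_1|^{-1/2}\dd y\le C(A+t^{-1/2})^{1/2}\le Ct^{-1/6}.
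\]
This proves the first two bounds. The other two follow in the same way, since $B$ has height and width $2\rho$.
\end{proof}

\subsection{The second deformation}

The outer parametrix is
\[
N=\frac12\begin{pmatrix}\nu+\nu^{-1}&-i(\nu-\nu^{-1})\\i(\nu-\nu^{-1})&\nu+\nu^{-1}\end{pmatrix},\qquad
\nu=\Bigl(\frac{k-\bar\alpha}{k-\alpha}\Bigr)^{1/4},\qquad\nu(\infty)=1 .
\]
It is analytic in $\CC^+\setminus\Sigma_0$, has determinant $1$, and is a real rotation on $\R\setminus\{\xi\}$. Its continuation through $\Sigma_0$ from the right equals $NJ$, and
\begin{equation}\label{Ninf}
N=I+\frac A{2k}J+\OO(k^{-2}),\qquad k\to\infty .
\end{equation}
Let $D=\{|k-\alpha|<A/4\}$ and $D'=\{|k-\alpha|<A/2\}$. Outside $D$, the matrix $N$ is bounded by an absolute constant. If $A=0$, both discs are empty and $N=I$.

Set $\tau=tA^3|G(\alpha)|$ if $A>0$, and $\tau=0$ if $A=0$. We also use the quantities
\[
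\eta=\frac1{1+tA^4/R^2},\qquad\varepsilon=\sup\bigl\{|T(k)-I|:k\in\overline{\CC^+},\ |z|\le2A\bigr\}.
\]
If $\tau<1$, the second bound in \eqref{G} gives
\begin{equation}\label{smallA}
A\le CR^{1/2}t^{-1/4}.
\end{equation}
If $\tau\ge1$, then $tA^2\ge1$, because $|G(\alpha)|\le1/A$. By \eqref{Poisson}, $|a(\alpha)|=e^{-4tAR}\le e^{-4tA^2}$. Since $b(\xi)\ge0$, we also have $|T(\xi)-I|\le2|a(\xi)|$. H\"older continuity and \eqref{AR} therefore give
\begin{equation}\label{eps}
\varepsilon\le2e^{-4tA^2}+CA^{1/2}\le\tfrac12,\qquad A\varepsilon\le Ct^{-1/2}\qquad(\tau\ge1).
\end{equation}

\begin{lemma}\label{lem:loc}
If $A>0$, there is a smooth matrix $E_\loc$ on $\overline{D'}$ with the following properties.
\begin{enumerate}[(i)]
\item $|E_\loc|\asymp|m_j|$ on $\overline\Omega_j\cap\overline{D'}\setminus D$, for $j=1,2,3$.
\item If $\tau\ge1$, then $m_jN^{-1}=E_\loc\bigl(I+\OO(\eta+\varepsilon)\bigr)$ on the same sets.
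\item $|\dbar E_\loc|\le C\beta|E_\loc|$ in $D'$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the annulus $\overline{D'}\setminus D$ we have $|\lambda|\asymp A$. Hence, by \eqref{G},
\begin{equation}\label{annulus}
|u|\asymp\tau,\qquad t|\lambda|^3|\im G|\ge c\,tA^4/R^2 .
\end{equation}
If $\tau<1$, take the analytic matrix $E_\loc=a^{-1/2}(\phi,\psi)$. Then (i) follows from \eqref{mj}, and (iii) is trivial.

Let $\tau\ge1$. Since $\re(iG)>0$, the function $Z=(3t)^{2/3}\lambda^2(iG)^{2/3}$ is analytic in $\CC^+$, with a simple zero at $\alpha$. We define its powers using $\arg Z=2\arg\lambda+\frac23\arg(iG)$, so that $\frac23Z^{3/2}=iu$.

Let $Y$ and $W_j$ be the matrices of Appendix~\ref{app}. The continuation of $Y(Z)$ through $\Sigma_0$ from the right equals $Y(Z)J$, just as for $N$. Thus $NY(Z)^{-1}$ is single valued near $\alpha$. It is $\OO(|k-\alpha|^{-1/2})$, and hence analytic at $\alpha$. Put
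\[
\mathcal A=(\mathcal A_-,\mathcal A_+)=NY(Z)^{-1}W_2(Z),\qquad E_\loc=a^{-1/2}(\phi,\ b_+\psi)\,\mathcal A^{-1}.
\]
The matrix $\mathcal A$ is analytic and $\det\mathcal A=1$, so $\det E_\loc=b_+$.

In $\overline\Omega_j$ we have $|\arg Z-(2j-1)\pi/3|\le2\pi/3-\vartheta$, where
\[
\vartheta=\frac23\Bigl(\frac\pi2-|\arg(iG)|\Bigr)\ge\frac{2|\im G|}{3|G|}.
\]
By Lemma~\ref{lem:Airy} and \eqref{annulus}, on the part of the annulus in $\overline\Omega_j$,
\begin{equation}\label{match}
NY^{-1}W_j=N\bigl(I+\OO(\eta)\bigr)e^{-iu\sigma_3}.
\end{equation}
The left side equals $(\mathcal A_--\mathcal A_+,\mathcal A_+)$, $(\mathcal A_-,\mathcal A_+)$ and $(\mathcal A_-,\mathcal A_+-\mathcal A_-)$ for $j=1,2,3$ respectively. Compare this with \eqref{mj}, and use $b_-=(1+aa_*)/b_+$ when $j=3$. We obtain
\[
m_j=E_\loc N\bigl(I+\OO(\eta)\bigr)\begin{pmatrix}1&d_j\\0&1/b_+\end{pmatrix},\qquad d_1=d_2=0,\qquad d_3=-\frac{a_*e^{2ih_-}}{b_+}.
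\]
Together with \eqref{eps} and Lemma~\ref{lem:h}(ii), this proves (ii). The matrix $E_\loc^{-1}m_j$ is bounded and has determinant $1/b_+$, which proves (i).

Finally, \eqref{beta} gives
\[
\dbar E_\loc=-\frac{\beta_+}{b_+}\,E_\loc\cdot a\,\mathcal A\diag(0,1)\mathcal A^{-1}.
\]
The last factor is analytic and has norm $|a||\mathcal A_+||\mathcal A_-|$. By \eqref{match}, on $\partial D'$ this norm is at most $C(|a|+|e^{2ih_+}|)$ in $\overline\Omega_1$, at most $C|a|$ in $\overline\Omega_2$, and at most $C(|a|+|e^{2ih_-}|)$ in $\overline\Omega_3$. These quantities are bounded by Lemma~\ref{lem:h}(ii). The maximum principle gives (iii).
\end{proof}

We now define
\[
E=m_jN^{-1}\quad\text{in }\Omega_j\setminus\overline D,\qquad E=E_\loc\quad\text{in }D .
\]

\subsection{The a priori bound}

The jumps of $E$ need not be small. We use instead that $E$ is unitary on $\R$.

\begin{proposition}\label{prop:bound}
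We have $|E|\le C$ in $\CC^+$, uniformly in $x$ and in large $t$.
\end{proposition}

\begin{proof}
Let $\mathcal M=\sup|E|$. By Lemma~\ref{lem:m}(i), $1\le\mathcal M<\infty$. Let $B(k,\rho)$ denote the \emph{hyperbolic} disc in $\CC^+$ with center $k$ and radius $\rho$.

\emph{Step 1: local analytic representatives.} We claim that there is an absolute constant $\rho_0>0$ with the following property. On every disc $B=B(k_1,\rho_0)$ there are a matrix $F$ and an analytic matrix $F_a$ with
\begin{equation}\label{rep}
|F|\asymp|E|,\qquad|F-F_a|\le Ct^{-1/6}\mathcal M .
\end{equation}
In each case $F_a(k)=F(k)-\frac1\pi\iint_B\dbar F(k')(k-k')^{-1}\dd^2k'$.

If $|k_1-\alpha|\le A/3$, then $B\subset D'$ for small $\rho_0$. We take $F=E_\loc$ and use Lemmas~\ref{lem:int} and \ref{lem:loc} together with \eqref{AR}. Otherwise $B$ is disjoint from $\overline D$. If $B$ also meets no arc, we take $F=E$ and use \eqref{dbarm} with Lemmas~\ref{lem:h}(ii) and \ref{lem:int}.

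Suppose now that $B$ is disjoint from $\overline D$ and meets $\Sigma_j$ at a point $k_2$. If $j=0$, continue all functions as in Lemma~\ref{lem:m}(ii), with $\lambda$ continued from the right. In all cases $\arg\lambda(k_2)=j\pi/3$. Outside $D$ we have $|\lambda'/\lambda|\le C/y$ with an absolute constant. By \eqref{G}, for small $\rho_0$ both $\arg\lambda$ and
\[
\arg u=3\arg\lambda+\arg G
\]
vary by less than $\pi/4$ on $B$. In particular, $B$ meets no other arc.

By \eqref{jump12}, \eqref{jump0} and Lemma~\ref{lem:h}(ii), the two matrices in \eqref{mj} adjacent to $\Sigma_j$ have comparable norms at every point of $B$ where
\begin{equation}\label{window}
(j-1)\pi\le\arg u\le j\pi .
\end{equation}
Call $\{\arg\lambda<j\pi/3\}$ the first side of $\Sigma_j$ and $\{\arg\lambda>j\pi/3\}$ the second. Since $-\pi<\arg G<0$, the upper inequality in \eqref{window} holds on the first side, and the lower one holds on the second.

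If $\arg u(k_2)\ge(j-\frac12)\pi$, the lower inequality holds on all of $B$. Then \eqref{window} holds on the first side, and we let $F$ be the matrix that belongs to the second side. Otherwise \eqref{window} holds on the second side, and we let $F$ be the matrix that belongs to the first. Either way $|F|\asymp|E|$ on $B$.

If $F=m_2$, it is already analytic. Suppose that $F$ is $m_1$ or $m_3$. The exponential in \eqref{dbarm} then has modulus at most $1$ on $B$. For $j=0$ this is Lemma~\ref{lem:h}(ii). For $j=1,2$ it follows from that lemma on one side, and from \eqref{window} and $e^{2ih_\pm}=ae^{\pm2iu}$ on the other.

Moreover, $\im k_2\le CR$ in this situation. For $j=0$ this holds because $A\le R$. For $j=1,2$, if $\im k_2/R$ is large, then \eqref{G} shows that $\arg u(k_2)$ is close to $2j\pi/3$, and our rule selects $m_2$. Hence $B$ has Euclidean radius at most $CR$. Lemma~\ref{lem:int} and \eqref{AR} now give \eqref{rep}.

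\emph{Step 2: a gain near the real axis.} Put $\delta=\mathcal M^{-1}+t^{-1/6}$. By \eqref{geom}, the sector $0<\arg z<\pi/4$ lies in $\Omega_1\setminus\overline D$. Subtract from $E$ the Cauchy transform of $\dbar E$ over this sector, which is $\OO(t^{-1/6}\mathcal M)$ by Lemma~\ref{lem:int}. The result is analytic and bounded by $C\mathcal M$. On the real side of the sector it is bounded by $C\delta\mathcal M$, since $|E|=1$ there. The two-constants theorem gives
\begin{equation}\label{start}
|E|\le C\delta^{1/2}\mathcal M\qquad\text{for }0<\arg z\le\pi/8 .
\end{equation}
The same argument applies for $7\pi/8\le\arg z<\pi$.

\emph{Step 3: propagation.} Suppose that $|E|\le\delta_1\mathcal M$ on $B(k_1,\rho_0/4)$, where $c\delta\le\delta_1\le C$. Apply Hadamard's three-circles theorem to $F_a$ and use \eqref{rep}. This gives $|E|\le C\delta_1^\kappa\mathcal M$ on $B(k_1,\rho_0/2)$, with an absolute constant $\kappa\in(0,1)$.

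Let $S=\{\arg z\le\pi/16\}\cup\{\arg z\ge15\pi/16\}$. For small $\rho_0$, the bound \eqref{start} holds on the hyperbolic $\rho_0/4$-neighborhood of $S$. Each use of the preceding paragraph enlarges this neighborhood by $\rho_0/4$. Every point of $\CC^+$ lies within an absolute hyperbolic distance of $S$. So after a fixed number of steps we obtain $\mathcal M\le C\delta^{\kappa'}\mathcal M$ with $\kappa'>0$. Hence $\delta\ge c$, and $\mathcal M\le2/c$ as soon as $t^{-1/6}\le c/2$.
\end{proof}

\subsection{Long-Time Asymptotics}

We can now prove Theorem~\ref{thm:main}. Extend $E$ to the lower half-plane by $E(\bar k)=\sigma_2\overline{E(k)}\sigma_2$. Since $E\in SU(2)$ on $\R\setminus\{\xi\}$, the extension is continuous there. The distribution $\dbar E$ therefore consists of the pointwise derivative and of the jumps across the arcs, the circle $\partial D$ and their reflections. We claim that it is a measure of total variation
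\begin{equation}\label{TV}
\|\dbar E\|\le C\bigl(R^{1/2}t^{-1/4}+t^{-1/2}\bigr).
\end{equation}
It suffices to consider $\CC^+$. We use Proposition~\ref{prop:bound} throughout.

\begin{itemize}
\item By Lemmas~\ref{lem:int} and \ref{lem:loc}(iii), the pointwise derivative contributes at most $C(t^{-2/3}+A^{3/2})\le Ct^{-1/2}$.

\item On $(\Sigma_1\cup\Sigma_2)\setminus D$ we have $y\asymp|z|\asymp|\lambda|$ and $|\mathrm dk|\le C|\mathrm d\lambda|$. By \eqref{jump12}, \eqref{arcs} and \eqref{G}, these arcs contribute at most
\[
C\int_0^\infty\exp\Bigl(-\frac{ct\rho^4}{(\rho+R)^2}\Bigr)\dd\rho\le C\bigl(R^{1/2}t^{-1/4}+t^{-1/2}\bigr).
\]

\item The contours $\Sigma_0\setminus D$ and $\partial D$ have length $\OO(A)$. If $\tau<1$, then \eqref{smallA} suffices. If $\tau\ge1$, we use \eqref{jump0}, \eqref{arcs} and \eqref{G} on the segment, and Lemma~\ref{lem:loc}(ii) on the circle. The contribution is at most
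\[
CA(\varepsilon+\eta)+C\int_0^Ae^{-ctA^3y/R^2}\dd y\le Ct^{-1/2}+C\min\Bigl\{A,\frac{R^2}{tA^3}\Bigr\}.
\]
The minimum is at most $R^{1/2}t^{-1/4}$.
\end{itemize}
This proves \eqref{TV}.

The function $E-\frac1{\pi k}*\dbar E$ is entire and belongs to $L^1(\CC)+L^\infty(\CC)$. It is therefore bounded, and so constant. Let $k\to\infty$ along the ray $\xi+i\R_+$. By Lemmas~\ref{lem:Jost} and \ref{lem:h}(i), $E\to e^{i\Theta\sigma_3/2}$. For large $k$ on this ray, $k/(k-k')$ is bounded uniformly for $k'$ in the support of $\dbar E$. Dominated convergence gives
\[
E=e^{i\Theta\sigma_3/2}+\frac{E^{(1)}}k+o(k^{-1}),\qquad|E^{(1)}|\le\frac1\pi\|\dbar E\| .
\]
The $(1,2)$ entry of $m_2=EN$ is $e_1^T\psi e^{-ih_+}$. Multiply it by $2ik$ and use \eqref{recover} and \eqref{Ninf}. In the limit,
\[
q(x,t)e^{-i\Theta/2}=iAe^{i\Theta/2}+2iE^{(1)}_{12}.
\]
With \eqref{TV}, this is \eqref{main} in the case $b(\xi)\ge0$. Undoing the phase rotation gives the general case. The bounds on $A$ and $R$ are \eqref{AR}. \qed

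\section{The Decay Rates}\label{sec:rates}

\subsection{The Proof of Theorem~\ref{thm:rates}}

For $A>0$ let $H(A)=\max_\xi\mathcal I(\xi,A)$. This function decreases strictly while $A^3H(A)$ is nondecreasing, so it is continuous. Since $\mu([\xi-A,\xi+A])\le3A^3H(A)$ for every $\xi$, each interval $\Delta$ of length at least $A$ satisfies
\begin{equation}\label{cover}
\mu(\Delta)\le3A^2H(A)\,|\Delta| .
\end{equation}
Taking a fixed $\Delta$ of positive measure shows that $H(A)\ge cA^{-2}$ for small $A$. By Proposition~\ref{prop:alpha}, $\xi$ runs through $\R$ as $x$ does. Thus $A_*$ is the solution of
\begin{equation}\label{Astar}
H(A_*)=8t,
\end{equation}
and $ct^{-1/2}\le A_*\le Ct^{-1/3}$ for large $t$.

(i) Apply \eqref{cover} with $A=A_*$ on dyadic intervals. For every $x$ this gives
\[
R\le\sqrt2A_*+\frac1{8t}\int_{|\sigma|>A_*}\frac{\mathrm d\mu}{\sigma^2}\le CA_* .
\]
The first assertion now follows from \eqref{main}. Next, let $M_*=\max_s\mu(\{s\})$. Then
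\[
M_*\le A^3H(A)\le\sup_\xi\mu\bigl([\xi-\sqrt A,\xi+\sqrt A]\bigr)+MA^{3/2}.
\]
The right side tends to $M_*$ as $A\to0$, because $\mu$ is finite. By \eqref{Astar}, $8tA_*^3\to M_*$, which gives the limit.

(ii) By \eqref{Astar}, $8tA_*^2=A_*^2H(A_*)$. The quantity $A^2H(A)$ is the maximum of the convolution of $\mu$ with the kernel $A^2(s^2+A^2)^{-3/2}$, which has integral $2$. If $a$ has no real zero, then $\mu$ has a bounded density, so $tA_*^2\le C$. If $a(s_0)=0$, the density of $\mu$ tends to infinity at $s_0$, so $tA_*^2\to\infty$. Both claims now follow from (i).

(iii) By \eqref{Poisson}, the lower bound on $|a|$ excludes atoms at the points $s_j$. Hence $\mu$ is absolutely continuous, with density $\frac2\pi\sum_jn_j\ln^+\frac1{|s-s_j|}+\OO(1)$. It follows that
\[
8tA_*^2=\frac{4n}\pi\ln\frac1{A_*}+\OO(1).
\]
So $A_*^2\sim n\ln t/(4\pi t)$, and (ii) applies.

(iv) Take any sequence with $t\to\infty$ and $X$ convergent. By \eqref{AR} and \eqref{xt}, the numbers $\tilde\xi=t^{1/3}(\xi-s_0)$ and $\tilde A=t^{1/3}A$ are bounded. We pass to a subsequence along which they converge. With $\rho=\frac12M_0^{1/3}$, we have
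\[
p:=P(\{s_0\})=\frac{\rho^3}{(\tilde\xi^2+\tilde A^2)^{3/2}}\le1 .
\]
For each $\delta>0$, H\"older's inequality gives
\[
\int_{s\ne s_0}\ell\dd P\le\Bigl(\frac{\mu(\{0<|s-s_0|<\delta\})}{8t}\Bigr)^{1/3}+\OO\Bigl(\frac1{t\delta^2}\Bigr).
\]
So the left side is $o(t^{-1/3})$. Since $\ell\ge A$ and $\ell\ge|\sigma|$, the limiting values satisfy
\[
\tilde A(1-p)=0,\qquad X=-(4+2p)\tilde\xi .
\]
If $p=1$, then $\tilde A^2=\rho^2-X^2/36$. If $p<1$, then $\tilde A=0$ and $|X|=4|\tilde\xi|+2\rho^3/\tilde\xi^2\ge6\rho$. In both cases $\tilde A^2=\max\{\rho^2-X^2/36,0\}$. Since $t^{1/3}|q|-t^{1/3}A\to0$ by \eqref{main}, this proves (iv). \qed

\subsection{The Proof of Theorem~\ref{thm:ex}}

We join two half-line potentials, each free of eigenvalues and spectral singularities. This is in the spirit of the examples in \cite{Zhou89}. We need the following classical theorem \cite{BC,FT,Zhou98}: \emph{every $r\in\mathcal S(\R)$ is the reflection coefficient of a potential $p\in\mathcal S(\R)$ whose coefficient $a_p$ has no zeros in $\overline{\CC^+}$.}

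Fix $M_0\ge0$ and $d\in(0,1)$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,\epsilon]$ and to $1$ on $[2\epsilon,\infty)$. For $k\in\CC^+$ set
\[
L(k)=\int_0^\infty e^{ikv}\Bigl(\frac{M_0}2+\frac{v^{d-1}}{\Gamma(d)}\Bigr)\chi(v)\dd v=\frac{M_0}{2(-ik)}+(-ik)^{-d}-L_\epsilon(k).
\]
Here $L_\epsilon$ is the same integral with $1-\chi$ in place of $\chi$. It is entire, and we take $\epsilon$ so small that $|L_\epsilon|\le\frac12$ in $\overline{\CC^+}$. Then
\[
\re L\ge|k|^{-d}\cos\frac{\pi d}2-\frac12\qquad\text{in }\overline{\CC^+}\setminus\{0\}.
\]
Consequently $|e^{-L}|\le e^{1/2}<2$, and $e^{-L}$ is smooth in $\overline{\CC^+}$ with a zero of infinite order at $0$. Repeated integration by parts shows that $L$ and all its derivatives decay faster than any power of $|k|$ at infinity. Hence
\[
r=1-e^{-L}
\]
belongs to $\mathcal S(\R)$, is analytic in $\CC^+$, and tends to $0$ at infinity there.

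Let $p$ be the corresponding potential. For $x\ge0$ and $t=0$, RH problem~\ref{rhp} is solved by taking the second factor of the jump matrix in $\CC^+$ and the inverse of the first factor in the lower half-plane. This solution has $m_{12}=0$ in $\CC^+$, so $p(x)=0$ for $x\ge0$. The left Jost vector of $p$ at $x=0$ is therefore $a_p(1,r)^T$.

Now put $q_0(x)=p(x)+\overline{p(-x)}$, a Schwartz function. If $v(x)$ solves the first equation of \eqref{Lax} for $q_0$, then so does $\sigma_1v(-x)$. Thus $\phi_0=a_p(1,r)^T$ and $\psi_0=a_p(r,1)^T$, and
\[
a=a_p^2(1-r^2)=a_p^2\,(2-e^{-L})\,e^{-L}.
\]
The only zero of $a$ in $\overline{\CC^+}$ is $k=0$. Moreover, $\ln|a|+\re L$ is a bounded harmonic function. By \eqref{Poisson},
\[
\mathrm d\mu=M_0\delta_0+\Bigl(\frac2\pi\cos\frac{\pi d}2\,|s|^{-d}+\OO(1)\Bigr)\dd s .
\]

If $M_0>0$, Theorem~\ref{thm:rates}(i) gives $t^{1/3}\|q(\cdot,t)\|_{L^\infty}\to\frac12M_0^{1/3}$. This is the case $\gamma=\frac13$. If $M_0=0$, scaling gives $H(A)=c_dA^{-2-d}+\OO(A^{-2})$ with $c_d>0$. By \eqref{Astar} and Theorem~\ref{thm:rates}(ii),
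\[
\|q(\cdot,t)\|_{L^\infty}\sim\Bigl(\frac{c_d}{8t}\Bigr)^{1/(2+d)}.
\]
The exponent $1/(2+d)$ takes every value in $(\frac13,\frac12)$. \qed

\appendix
\section{The Airy Model Problem}\label{app}

Let $w_\pm(Z)=2\sqrt\pi\,e^{\mp i\pi/6}\Ai(e^{\mp2\pi i/3}Z)$ and $\mathbf w_\pm=(w_\pm,w_\pm')^T$. The connection formula
\begin{equation}\label{conn}
\Ai(Z)+e^{2\pi i/3}\Ai(e^{2\pi i/3}Z)+e^{-2\pi i/3}\Ai(e^{-2\pi i/3}Z)=0
\end{equation}
gives $w_--w_+=2i\sqrt\pi\Ai(Z)$. Define
\[
W_1=(\mathbf w_--\mathbf w_+,\mathbf w_+),\qquad W_2=(\mathbf w_-,\mathbf w_+),\qquad W_3=(\mathbf w_-,\mathbf w_+-\mathbf w_-),
\]
\[
Y(Z)=Z^{-\sigma_3/4}\begin{pmatrix}i&1\\-i&1\end{pmatrix}.
\]
The matrices $W_j$ are entire, $\det Y=2i$, and $Y(e^{-2\pi i}Z)=Y(Z)J$. We need the classical asymptotics up to the edges of their sectors of validity.

\begin{lemma}\label{lem:Airy}
Let $j\in\{1,2,3\}$, $c_0>0$ and $0\le\vartheta\le\pi/3$. If $|Z|\ge c_0$ and $|\arg Z-(2j-1)\pi/3|\le2\pi/3-\vartheta$, then
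\[
W_j(Z)=Y(Z)\Bigl(I+\OO\Bigl(\frac1{1+\vartheta|Z|^{3/2}}\Bigr)\Bigr)e^{-\frac23Z^{3/2}\sigma_3},
\]
with a constant that depends only on $c_0$. Moreover, $\det W_j=2i$.
\end{lemma}

\begin{proof}
For $|\zeta|\ge c_0$ and $|\arg\zeta|\le\pi$ write
\[
2\sqrt\pi\Ai(\zeta)=\zeta^{-1/4}e^{-\frac23\zeta^{3/2}}(1+\epsilon_1),\qquad
2\sqrt\pi\Ai'(\zeta)=-\zeta^{1/4}e^{-\frac23\zeta^{3/2}}(1+\epsilon_2).
\]
For $|\arg\zeta|\le2\pi/3$, both errors are $\OO(|\zeta|^{-3/2})$ \cite[Chapter 11]{Olver}. For $2\pi/3\le|\arg\zeta|\le\pi-\vartheta$, formula \eqref{conn} reduces the matter to the previous case and adds an error
\[
\OO\Bigl(\exp\bigl(-\tfrac43|\zeta|^{3/2}\sin\tfrac{3\vartheta}2\bigr)\Bigr).
\]
So both errors are $\OO(1/(1+\vartheta|\zeta|^{3/2}))$ whenever $|\arg\zeta|\le\pi-\vartheta$.

Put $\zeta_l=e^{-2\pi il/3}Z$. The functions $w_--w_+$, $w_+$, $w_-$ and $w_+-w_-$ equal $2\sqrt\pi\,c_l\Ai(\zeta_l)$ for $l=0,1,2,3$, with $c_l=i,\ e^{-i\pi/6},\ e^{i\pi/6},\ -i$ respectively. The columns of $W_j$ involve $l=j-1$ and $l=j$, and for these $|\arg\zeta_l|\le\pi-\vartheta$. Substituting $\zeta_l^{-1/4}=e^{i\pi l/6}Z^{-1/4}$ and $\zeta_l^{3/2}=(-1)^lZ^{3/2}$ gives the stated formula. Finally, $\det W_j$ is a Wronskian of two solutions of $w''=Zw$. It is therefore constant, and its value is read off at infinity.
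\end{proof}

\end{document}
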